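\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\mc}{\mathcal}
\newcommand{\mg}{\mathfrak}
\newcommand{\msf}{\mathsf}
\newcommand{\wt}{\widetilde}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\tl}{\mathfrak{t}}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title[Hecke correspondences and incompressibility]{Hecke correspondences and incompressibility of congruence covers: beyond good reduction}
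\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the essential dimension of congruence covers from below by using a Hecke correspondence which is $p$-adically contracting at a special point. For an arbitrary Shimura variety, possibly compact or of exceptional type, we prove that the principal congruence cover of any parahoric level, and each later step of the congruence tower, is $p$-incompressible if the group is quasi-split at $p$. At the remaining primes we prove this for all sufficiently deep steps. We also show that for odd $p$ the multiplication by $p$ map of an abelian variety is $p$-incompressible in every characteristic other than $p$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X'\to X$ be a finite, generically \'etale cover of an integral variety over an algebraically closed field, and let $p$ be a prime. The \emph{essential dimension at $p$}, written $\ed(X'/X;p)$, is the least $e$ such that, after a generically finite base change of degree prime to $p$, the cover is birational to the pullback of a cover of an $e$-dimensional variety. The cover is \emph{$p$-incompressible} if $\ed(X'/X;p)=\dim X$.

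Farb, Kisin and Wolfson \cite{FKW} proved that the principal level $p$ cover of many Shimura varieties of Hodge type is $p$-incompressible when the reduction at $p$ has ordinary points. Fakhruddin and Saini \cite[Theorem 5.1]{FS} went beyond the ordinary case for unitary Shimura varieties of odd rank $2\delta+1$. They require each signature to be definite or $\{\delta,\delta+1\}$, and $p$ to be an odd prime of good reduction which splits completely in the totally real field. Both articles work with integral models. Other results come from the boundary of a toroidal compactification (\cite{BF}, \cite[Theorem 3]{FKW2}), so they do not apply to compact varieties. For mixed Shimura varieties see \cite{Chen}.

The purpose of this paper is to give a method which needs neither an integral model nor a boundary. The following is a special case of our main result (Theorem \ref{t:main} and Corollary \ref{c:main}). We write $\msf G_{x,r}\subset \msf G(\Q_p)$ for the Moy--Prasad subgroups \cite{MP}, normalised so that $p$ has valuation $1$.

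\begin{thm}\label{t:qs}
Let $\msf G$ be the group of an arbitrary Shimura datum and let $p$ be a prime such that $\msf G$ is quasi-split over $\Q_p$. For every point $x$ of the building, every $r\ge 0$ and every level away from $p$, the Shimura variety of level $\msf G_{x,r+1}$ is a $p$-incompressible cover of the one of level $\msf G_{x,r}$.
\end{thm}

For $x$ hyperspecial and $r=0$ this is the cover $S(p)\to S$ of \cite{FS}. Thus all the conditions there on the rank, the signatures and the splitting of $p$ can be dropped. The theorem also applies to $p=2$, to ramified primes, to every parahoric level, and to compact Shimura varieties of type $E_6$ and $E_7$.

The hypothesis we actually use is a condition on the Tits index, weaker than being quasi-split. It holds at \emph{every} prime for Hermitian forms of odd rank and for quadratic forms of rank at least five (Example \ref{e:all}). With no hypothesis on $p$ we can treat all sufficiently deep levels (Theorem \ref{t:deep}), and this has the following consequence.

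\begin{thm}\label{t:almost}
Let $G\subset \GL_m$ be a simply connected semisimple $\Q$-group, with no $\Q$-simple factor compact over $\R$, whose symmetric space $\msf X$ is Hermitian. Let $\Gamma(N)$ be the principal congruence subgroup of level $N$ of $G(\Q)\cap\GL_m(\Z)$. Then
$\Gamma(p^n)\backslash\msf X\to\Gamma(p^{n-1})\backslash\msf X$
is $p$-incompressible for all but finitely many prime powers $p^n$.
\end{thm}

In particular the same holds for $\Gamma(p^n)\backslash\msf X\to\Gamma(1)\backslash\msf X$, as predicted by \cite[Conjecture 1]{BF}. One expects Theorem \ref{t:qs} to hold at all primes. We do not prove this; Remark \ref{r:left} describes the cases that are left.

The second subject of \cite{FS} is Brosnan's conjecture that multiplication by $p$ on an abelian variety is $p$-incompressible. In characteristic zero this is proved for large $p$ in \cite{FKW2}, and incompressibility for all $p$ is proved in \cite{KZ}. The question in positive characteristic is raised in \cite[Remark 6.8(3)]{FS}, where it is noted that for a given abelian variety the answer was not known for any $p$. We answer it for odd $p$.

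\begin{thm}\label{t:abintro}
Let $p$ be odd and let $A$ be an abelian variety over an algebraically closed field of characteristic different from $p$. Then $[p]:A\to A$ is $p$-incompressible.
\end{thm}

As in \cite{FS}, our bounds for Shimura varieties come from the differential of a cover with unipotent, usually noncommutative, Galois group. In \S\ref{s:der} we show that a cover is $p$-incompressible if its differential is almost divisible by $p$ on some smooth formal model. In \S\ref{s:uni} we attach a torsor on affine space to a unipotent group with a torus action. We show that it is characterised by its symmetries, and that its finite layers satisfy this criterion. In \S\ref{s:shim} we find a germ of this torsor on the stable manifold of a Hecke correspondence at a special point. This replaces Serre--Tate theory, and the one deep input is the nondegeneracy of the geometric Sen operator, due to Rodr\'iguez Camargo \cite{RC2}. A germ only sees very deep level, but the Hecke correspondence moves the unipotent part of any level subgroup arbitrarily deep without changing the cover. The theorems on Shimura varieties are deduced from this in \S\ref{s:ed}. Theorem \ref{t:abintro} is proved in \S\ref{s:ab} by an independent argument in equivariant cohomology.

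\subsection{Notation}
We let $C$ be the completion of $\overline{\Q}_p$ and $O$ its ring of integers, and we fix an isomorphism $\Z_p(1)\cong\Z_p$. For rational $\ve$, $p^{\ve}$ is any element of $C$ of absolute value $|p|^{\ve}$. Formal schemes over $O$ are written $\mc X,\mc X',\dots$ and their generic fibres $X,X',\dots$. A \emph{polydisc} in a finite dimensional $C$-vector space is a finitely generated $O$-lattice, viewed as an affinoid. Its fundamental group $\pi_1$ classifies finite \'etale covers and is based at the origin. Assertions about covers of disconnected varieties refer to each connected component of the source and its image.

\section{Derivations and essential dimension}\label{s:der}

Let $E$ be an \'etale algebra over a field $F$ containing the base field. Then $\ed(E/F;p)$ is the least transcendence degree of a field $F_0$ such that $E\otimes_FF_1\cong E_0\otimes_{F_0}F_1$ for some finite extension $F_1\supset F_0$ of $F$ of degree prime to $p$ and some \'etale $F_0$-algebra $E_0$. This number does not increase when $F$ is replaced by an extension $F'$, since $F_1\otimes_FF'$ has a residue field of degree prime to $p$ over $F'$. It does not increase when $E$ is replaced by a direct factor, since we may take $F_0$ algebraically closed in $F_1$.

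\begin{lem}\label{l:fibre}
Let $S'\to S$ be a finite \'etale cover of a smooth connected variety over $C$. Let $F$ be a complete valued extension of $C$ and $s\in S(F)$. Then $\ed(S'_s/F;p)\le \ed(S'/S;p)$.
\end{lem}

\begin{proof}
There are a dense open $S^o\subset S$, a finite \'etale $S_1\to S^o$ of degree prime to $p$, and a morphism $S_1\to Y$ with $\dim Y=\ed(S'/S;p)$, such that $S'\times_SS_1$ is pulled back from a finite \'etale cover of $Y$. This proves the lemma for $s\in S^o(F)$. By smoothness $S^o(F)$ is dense in $S(F)$, and by Krasner's lemma the isomorphism class of $S'_s$ is locally constant in $s$.
\end{proof}

The next lemma uses Taylor expansion at a generic point, a device of Dwork from the theory of $p$-adic differential equations (see \cite{Ked}). Put $\omega=|p|^{1/(p-1)}$.

\begin{lem}\label{l:taylor}
Let $F$ be a complete valued extension of $C$. Let $\partial$ be a derivation of $F$ which vanishes on a subfield $F_0$ and satisfies $|\partial a|\le|a|$ for all $a$. Let $E_0$ be an \'etale $F_0$-algebra and $L$ a field factor of $E_0\otimes_{F_0}F$ with $[L:F]\le n$. Then the extension of $\partial$ to $L$ satisfies $|\partial y|\le\omega^{1/n-1}$ whenever $|y|\le1$.
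\end{lem}

\begin{proof}
Fix $0<R<\omega$ and let $\|\cdot\|$ be the Gauss norm of radius $R$ on power series in $z$. Consider the ring homomorphism $\tau(y)=\sum_k\partial^k(y)z^k/k!$ from $L$ to $L[[z]]$. Since $|k!|\ge\omega^{k-1}$ for $k\geq 1$, the series $\tau(a)$ converges on $|z|\le R$ for $a\in F$, and $\|\tau(a)-a\|\le R|a|$. The image of $E_0$ is algebraic over $F_0$, so it is killed by $\partial$. It spans $L$ over $F$, so $\tau(y)$ converges on $|z|\le R$ for all $y\in L$.

Let $|y|\le 1$, and let $P$ be the minimal polynomial of $y$ over $F$, of degree $m\le n$. The series $\tau(y)$ is a root of the monic polynomial $P^{\tau}$, whose coefficients have norm at most $1$. Hence $\|\tau(y)\|\le1$ and
\[
\|P(\tau(y))\|=\|(P-P^\tau)(\tau(y))\|\le R .
\]
On the other hand $\|\tau(y)-y'\|\ge|\partial y|R$ for each root $y'$ of $P$. The Gauss norm is multiplicative, so $(|\partial y|R)^m\le R$. Thus $|\partial y|\le R^{1/n-1}$, and we let $R$ tend to $\omega$.
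\end{proof}

\begin{prop}\label{p:crit}
Let $S'\to S$ be as in Lemma \ref{l:fibre}. Let $f:\mc X'\to\mc X$ be a morphism of smooth connected affine formal schemes over $O$ of relative dimension $e$. Suppose that
\begin{enumerate}
\item there is a morphism $X\to S^{\mathrm{an}}$ such that $X'$ is, over $X$, a connected component of $X\times_SS'$ of degree at most $n$;
\item the map $f^*\Omega_{\mc X}\to\Omega_{\mc X'}$ is divisible by $p^{1-\ve}$ for some $\ve<1/n$.
\end{enumerate}
Then $\ed(S'/S;p)\ge e$.
\end{prop}

\begin{proof}
The supremum norms of $X$ and $X'$ are multiplicative. Let $F\subset L$ be the completed fraction fields of their rings of functions. We get a point $s\in S(F)$ such that $L$ is a factor of the algebra $E$ of $S'_s$, and $[L:F]\le n$. Suppose that $\ed(S'/S;p)<e$. By Lemma \ref{l:fibre} there is an extension $F_1/F$ of degree prime to $p$ such that $E\otimes F_1$ is defined over a subfield $F_0$ of transcendence degree less than $e$ over $C$.

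Choose functions $y_1,\dots,y_e$ on $\mc X$ which are \'etale coordinates at the generic point of the special fibre, and likewise $y'_1,\dots,y'_e$ on $\mc X'$. The derivations $\partial/\partial y_i$ preserve the valuation ring of $F$. The value group of $F$ is divisible and the defect of a finite extension is a power of $p$, so $F_1/F$ is unramified. Hence these derivations also preserve the valuation ring of $F_1$. Some combination $\partial=\sum a_i\,\partial/\partial y_i$, with $a_i\in F_1$ and $\max|a_i|=1$, kills a transcendence basis of $F_0$, and therefore kills $F_0$.

Apply Lemma \ref{l:taylor} to a field factor of $L\otimes_FF_1$. It gives $|\partial y_j'|\le\omega^{1/n-1}\le|p|^{1/n-1}$. By (2) we have $dy_i=\sum b_{ij}\,dy'_j$ with $|b_{ij}|\le|p|^{1-\ve}$. Therefore $|a_i|=|\partial y_i|\le|p|^{1/n-\ve}<1$ for all $i$, a contradiction.
\end{proof}

\section{Torsors under unipotent groups}\label{s:uni}

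\subsection{Germs of torsors}
Let $y$ be a point of a smooth rigid space $Y$ over $C$, and let $H$ be a $p$-adic Lie group. By a \emph{germ of $H$-torsor} at $y$ we mean a continuous homomorphism $\rho:\pi_1(B)\to H$, where $B$ is a polydisc neighbourhood centred at $y$, taken up to shrinking $B$. Such germs can be pulled back along pointed germs of analytic maps. A finite \'etale cover splits near $y$, so the groups $\rho(\pi_1(B))$ tend to $\{1\}$ as $B$ shrinks to $y$.

Let $V$ be a $\Q_p$-vector space with basis $v_i$, and let $\phi=\sum\phi_iv_i:(Y,y)\to(V\otimes C,0)$ be an analytic germ. The $p$-power roots of $\exp\phi_i$ define a germ of $\Z_p$-torsor $\kappa(\phi_i)$. We put $\kappa(\phi)=\sum\kappa(\phi_i)v_i$.

\begin{lem}\label{l:kummer}
The map $\kappa$ is a bijection, natural in $Y$ and $V$, from analytic germs $(Y,y)\to(V\otimes C,0)$ to germs of $V$-torsors.
\end{lem}

\begin{proof}
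The map is $\Q_p$-linear, so we may assume that $V=\Q_p$. Let $R(B)$ be the group of units on $B$ with value $1$ at the origin. Since $\mathrm{Pic}(B)=0$, Kummer theory identifies $\mathrm{Hom}(\pi_1(B),\Z_p)$ with the $p$-adic completion $\widehat R(B)$. Let $I$ be the additive group of functions on $p^2B$ which vanish at the origin and have norm at most $|p|^2$. It is $p$-adically complete, so $\log:R(B)\to I$ extends to $\widehat R(B)$. We also have $\exp:I\to\widehat R(p^2B)$. Composing these maps in either order gives restriction to a smaller polydisc, so they are mutually inverse on germs.
\end{proof}

\subsection{The standard torsor}
A \emph{pair} $(U,W)$ consists of a unipotent group $U$ over $\Q_p$, with Lie algebra $\mg u$, and a commutative ideal $W\subset\mg u\otimes\overline{\Q}_p$. We also write $W$ for the associated rigid affine space over $C$. A morphism of pairs is a homomorphism which respects the ideals.

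We use the period sheaves $\BB_e\subset\BB_\dR\supset\BB^+_\dR$ on perfectoid spaces over $C$, and Fontaine's element $t$. We need two facts, for which see \cite[\S II.2]{FaSc}. First, the sequence of pro-\'etale sheaves
\begin{equation}\label{e:fund}
0\to\Q_p\to\BB_e\to\BB_\dR/\BB_\dR^+\to0
\end{equation}
is exact. Second, $t\BB_e\cap\BB_\dR^+$ is the inverse limit, under the $p$-th power map, of the open unit disc $\widehat{\mathbb G}_m$ around $1$, and reduction modulo $t$ is the logarithm of the zeroth component.

The assumption on $W$ implies that $\mg l=W\otimes_{\overline{\Q}_p} t^{-1}\BB_\dR^++\mg u\otimes\BB_\dR^+$ is a sheaf of nilpotent Lie algebras. Define a sheaf of groups by
\[
\wt U=U(\BB_e)\cap\exp\mg l\subset U(\BB_\dR).
\]
Groups of this kind occur in \cite[\S4.2]{CS} and \cite[\S III.5]{FaSc}. The quotients considered below are analogues of the cascades of \cite{Moo}; see also \cite{DvH}.

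Write a section of $\wt U$ as $g=\exp(w/t)u$, with $w\in W\otimes\BB_\dR^+$ and $u\in U(\BB^+_\dR)$. Let $\pi(g)\in W$ and $\lambda(g)\in\GL(W)$ be the reductions modulo $t$ of $w$ and of $\mathrm{Ad}(u)$. They are well defined, and
\[
\pi(gg')=\pi(g)+\lambda(g)\pi(g').
\]
Induction along the central series, using \eqref{e:fund}, gives $U(\BB_e)/U(\Q_p)=U(\BB_\dR)/U(\BB_\dR^+)$ as sheaves. So $\pi:\wt U\to W$ is a right $U(\Q_p)$-torsor. The group $\wt U(C)$ acts on it from the left, covering affine transformations of $W$.

For a compact open subgroup $N\subset U(\Q_p)$, the quotient $D_N=\wt U/N$ is a pointed rigid space, separated and \'etale over $W$ \cite[Lemmas 10.13 and 15.6]{Sch}. The map $D_N\to W$ is an isomorphism near the base point. Hence $\wt U$ defines a germ of $U(\Q_p)$-torsor $\rho_U$ at $0\in W$. All of this is functorial in the pair. If $U=V$ is commutative and $\Lambda\subset V$ is a lattice, the second fact above shows that
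\begin{equation}\label{e:comm}
D_\Lambda=\{u\in\Lambda\otimes\widehat{\mathbb G}_m:\log u\in W\},\qquad \rho_V=\kappa(W\hookrightarrow V\otimes C).
\end{equation}

Now fix a $\Q_p$-torus $T$ and $\mu\in X_*(T_{\overline{\Q}_p})\otimes\Q$. A \emph{$T$-group} is a unipotent group $U$ with an action of $T$ such that $\mu$ has weights in $\{0,1\}$ on $\mg u$. The weight one space $W_U$ makes it into a pair. If $T$ acts linearly on a vector space $E$, a germ of $U(\Q_p)$-torsor $\rho$ at $0\in E$ is \emph{equivariant} under $\gamma\in T(\Q_p)$ if $\gamma^*\rho=\gamma\circ\rho$. The germ $\rho_U$ is equivariant under all of $T(\Q_p)$.

\begin{lem}\label{l:rigid}
Let $U$ be a $T$-group and $E$ a representation of $T_C$ on which $\mu$ has weight one. Let $\rho$ be a germ of $U(\Q_p)$-torsor at $0\in E$ which is equivariant under a Zariski dense subgroup of $T(\Q_p)$. Then $\rho=\vt^*\rho_U$ for a $T$-equivariant linear map $\vt:E\to W_U$.
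\end{lem}

\begin{proof}
If $U$ is commutative, then $\rho=\kappa(\vt)$ for a unique analytic germ $\vt$, by Lemma \ref{l:kummer}. By density each homogeneous component of $\vt$ is $T$-equivariant. The component of degree $k\ge 1$ therefore takes values in the weight $k$ space of $\mu$. So $\vt$ is linear with image in $W_U$, and we conclude by \eqref{e:comm}.

In general let $Z$ be the centre of $U$. By induction, the image of $\rho$ in $U/Z$ comes from an equivariant linear map $E\to W_{U/Z}$. Lift this to an equivariant linear map $\vt_0:E\to W_U$. Then $\rho\cdot(\vt_0^*\rho_U)^{-1}$ is an equivariant germ of $Z(\Q_p)$-torsor, so it equals $\vt_1^*\rho_Z$ for some $\vt_1$. Functoriality for the multiplication map $U\times Z\to U$ gives $\rho=(\vt_0+\vt_1)^*\rho_U$.
\end{proof}

\subsection{Tangent lattices}
Let $(U,W)$ be a pair and $B\subset W$ a polydisc. Let $X_N(B)$ be the connected component of the base point in the preimage of $B$ in $D_N$. If it is finite over $B$ for one $N$, then it is so for all $N$. In this case $\rho_U$ is defined on $\pi_1(B)$, and $X_N(B)$ is the cover attached to $\rho_U^{-1}(N)$. We then put $\wt B=\varprojlim_NX_N(B)\subset\wt U$, and we call $B$ \emph{good} if moreover $\lambda(g)B=B$ for all $g\in\wt B(C)$.

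Automorphisms of the pair preserve goodness, and so does intersection with the Lie algebra of a subgroup of $U$. If $U$ is commutative then every polydisc is good, by \eqref{e:comm}.

\begin{lem}\label{l:good}
\begin{enumerate}
\item For any polydisc $B$, the polydisc $p^kB$ is good for $k\gg0$.
\item If $B$ is good, then $\wt B(C)$ acts transitively on $X_N(B)(C)$, and $\mc X_N(B)=\Spf\mc O^\circ(X_N(B))$ is a smooth connected formal scheme over $O$.
\end{enumerate}
\end{lem}

\begin{proof}
The condition that $\lambda(g)$ preserve $B$ defines an open neighbourhood of the identity in $\wt U=\varprojlim D_N$. This contains the preimage of a neighbourhood of the base point of some $D_N$. For large $k$, the space $X_N(p^kB)$ maps isomorphically to $p^kB$ and lies in that neighbourhood. This proves (1).

If $B$ is good, an element $g\in\wt B(C)$ acts on $W$ by an affine map preserving $B$. It sends the base point of $D_N$ into $X_N(B)$, so it preserves $X_N(B)$. Every $C$-point of $X_N(B)$ lifts to $\wt B$, which gives transitivity. Since $C$ is algebraically closed, $\mc X_N(B)$ is flat and topologically of finite presentation over $O$, with reduced connected special fibre \cite[\S6.4.3]{BGR}. The special fibre is generically smooth, and its automorphisms are transitive on closed points. So it is smooth.
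\end{proof}

For good $B$ let $\tl_N=\tl_N(B)\subset W$ be the tangent lattice of $\mc X_N(B)$ at the base point. A morphism of pairs which takes $N$ into $N_1$ and $B$ into $B_1$ takes $\tl_N(B)$ into $\tl_{N_1}(B_1)$. If $N'\subset N$ and $\tl_{N'}\subset c\,\tl_N$, then by transitivity the differential of $\mc X_{N'}(B)\to\mc X_N(B)$ is divisible by $c$ at every $O$-point, and hence is divisible by $c$.

In what follows, subgroups and quotients are given the induced ideals and polydiscs.

\begin{lem}\label{l:smooth}
Let $B$ be good and let $q:U\to V$ be a commutative quotient. Put $\Lambda=q(N)$, and suppose that $q(\tl_N)=\tl_\Lambda$. Then for any subspace $V_1\subset V$, with preimage $U_1\subset U$, we have
\[
\tl_{N\cap U_1}=\tl_N\cap q^{-1}(\tl_{\Lambda\cap V_1}).
\]
\end{lem}

\begin{proof}
The morphism $\mc X_N\to\mc X_\Lambda$ is smooth at the base point by hypothesis, and hence everywhere by transitivity. So $\mc Y=\mc X_N\times_{\mc X_\Lambda}\mc X_{\Lambda\cap V_1}$ is a smooth affine formal scheme, and its tangent lattice is the right hand side. Both $Y$ and $X_{N\cap U_1}$ are finite \'etale over the polydisc of $U_1$. The map $X_{N\cap U_1}\to Y$ is injective on the fibre over $0$, because $U_1(\Q_p)/(N\cap U_1)$ injects into $U(\Q_p)/N$. It is therefore the inclusion of a connected component. Since $\mc Y$ is smooth we have $\mc Y=\Spf\mc O^\circ(Y)$, so $\mc X_{N\cap U_1}$ is a connected component of $\mc Y$.
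\end{proof}

\begin{lem}\label{l:comm}
Let $(V,W)$ be a commutative pair, $\Lambda\subset V$ a lattice, $\Lambda_W=W\cap(\Lambda\otimes O)$, and $\ve>0$. The inclusion
\[
\tl_{p\Lambda}(B)\subset p^{1-\ve}\,\tl_\Lambda(B)
\]
holds for all sufficiently large polydiscs $B$. It also holds for $B=p^{-k}\Lambda_W$ for some integer $0\le k\le2\dim W/\ve$.
\end{lem}

\begin{proof}
Multiplication by $p$ is an automorphism of the pair, so $\tl_{p\Lambda}(B)=p\,\tl_\Lambda(p^{-1}B)$. The lattice $\tl_\Lambda(B)$ increases with $B$. If $B\supset\Lambda_W$, then $p^2\Lambda_W\subset\tl_\Lambda(B)\subset\Lambda_W$. Indeed, by \eqref{e:comm} the exponential maps $p^2\Lambda_W$ into $X_\Lambda(B)$, and the coordinates of $\Lambda\otimes\widehat{\mathbb G}_m$ are bounded by $1$.

Let $\nu(B)\in[0,2\dim W]$ be the sum of the valuations of the elementary divisors of $\tl_\Lambda(B)$ in $\Lambda_W$. It is a nonincreasing function of $B$. The required inclusion holds as soon as $\nu(B)-\nu(p^{-1}B)\le\ve$, and both assertions follow.
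\end{proof}

\subsection{The main example}\label{s:ex}
Let $G$ be a reductive group over $\Q_p$ and $x$ a point of its building. Choose a maximal split torus $A$ whose apartment contains $x$, and a minimal parabolic $P\supset A$ with unipotent radical $U$. Put $U_{x,r}=U(\Q_p)\cap G_{x,r}$. There is a maximal $\Q_p^{\mathrm{ur}}$-split torus $A'\supset A$ defined over $\Q_p$ \cite[5.1.12]{BT2}. Its centraliser $T$ is a maximal torus, since $G$ is quasi-split over $\Q_p^{\mathrm{ur}}$.

Write $\mg u=\bigoplus V_a$, where $a$ runs over the positive roots of $A$. Let $U_a$ be the subgroup with Lie algebra $V_a\oplus V_{2a}$, where $V_{2a}=0$ if $2a$ is not a root. Fix $r\ge0$ and put $N=U_{x,r}$ and $N'=U_{x,r+1}$. Each of $N$ and $N'$ is the product of its intersections with the $U_a$ for indivisible $a$, taken in any order \cite[6.4.9]{BT1}.

\begin{lem}\label{l:bt}
For indivisible $a$ there are lattices $\Lambda_a\subset V_a$ and $\Lambda_{2a}\subset V_{2a}$, and a $T$-equivariant quadratic map $Q:V_a\to V_{2a}$, with the following property. In the coordinates $(v,z)\mapsto\exp(v+Q(v)+z)$ on $U_a$,
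\[
N\cap U_a=\Lambda_a\times\Lambda_{2a},\qquad N'\cap U_a=p\Lambda_a\times p\Lambda_{2a}.
\]
\end{lem}

\begin{proof}
We first work over $\Q_p^{\mathrm{ur}}$. The group $U_a$ and its filtration subgroups are then products over the indivisible roots of $A'$ which restrict to $a$ or $2a$. The factors are described in \cite[\S\S4.1--4.3]{BT2}. A factor may be the additive group of a field, filtered by fractional ideals. Otherwise it is the group $\{(u,v):v+\bar v=u\bar u\}$ attached to a quadratic extension of fields. In that case one uses the coordinates $(u,v-\eta u\bar u)$, where $\eta$ has trace one and maximal valuation, and the filtration subgroups are products of fractional ideals. In both cases the coordinates are $T$-equivariant, and increasing $r$ by $1$ multiplies the ideals by $p$.

We obtain a $T$-equivariant isomorphism of varieties $V_a\times V_{2a}\to U_a$, which we normalise to have the identity as its differential. The weights of $A$ force it to have the stated form.

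The lattices are Galois stable, being the image of the filtration subgroup in $U_a/U_{2a}$ and its intersection with $U_{2a}$. So they descend to $\Z_p$. Let $\mc Q$ be the $\Z_p^{\mathrm{ur}}$-module of $T$-equivariant quadratic maps which take the first lattice into the second. The Galois conjugates of $Q$ differ from $Q$ by elements of $\mc Q$, and we are free to modify $Q$ by any such element. By \'etale descent $H^1(\mathrm{Gal}(\Q_p^{\mathrm{ur}}/\Q_p),\mc Q)=0$. We may therefore choose $Q$ rational over $\Q_p$, and then take Galois invariants.
\end{proof}

Suppose that $\mu$ makes $U$ a $T$-group, and put $W=W_U$. We call $\gamma\in T(\Q_p)$ \emph{contracting} if $|\alpha(\gamma)|<1$ for all roots $\alpha$ of $T$ in $U$.

\begin{prop}\label{p:tangent}
Let $\gamma$ be contracting and $\ve>0$. Put $N_n=\gamma^nN\gamma^{-n}$ and $N'_n=\gamma^nN'\gamma^{-n}$. There are arbitrarily small good polydiscs $B\subset W$ such that the differential of $\mc X_{N'_n}(B)\to\mc X_{N_n}(B)$ is divisible by $p^{1-\ve}$ for all large $n$.
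\end{prop}

\begin{proof}
In the coordinates of Lemma \ref{l:bt} the group law of $U_a$ is
\[
(v,z)(v',z')=(v+v',\,z+z'+\beta(v,v')),
\]
where $\beta$ is bilinear and $T$-equivariant, and $\beta(\Lambda_a,\Lambda_a)\subset\Lambda_{2a}$. Define an auxiliary $T$-group $H_a=V_a\times V_a\times V_{2a}$ by
\[
(v_1,v_2,z)(v_1',v_2',z')=(v_1+v_1',\,v_2+v_2',\,z+z'+\beta(v_1,v_2')).
\]
Then $U_a$ is the preimage in $H_a$ of the diagonal of $V_a\times V_a$. It meets the subgroup $M_a=\Lambda_a\times\Lambda_a\times\Lambda_{2a}$ in $N\cap U_a$.

Choose polydiscs $B_a\subset W_{V_a}$ for all positive roots $a$. They determine polydiscs for $U$ and for each $H_a$. By Lemma \ref{l:good}, these are all good after scaling by a large power of $p$. Let $B=\bigoplus B_a$. Conjugation by $\gamma^{-n}$ identifies the morphism in the statement with $\mc X_{N'}(\gamma^{-n}B)\to\mc X_N(\gamma^{-n}B)$. From now on we form all tangent lattices using the polydiscs $\gamma^{-n}B_a$. We claim that
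\begin{equation}\label{e:sum}
\tl_N=\bigoplus_a\tl_{\Lambda_a},\qquad\tl_{N'}=\bigoplus_a\tl_{p\Lambda_a}.
\end{equation}
The two proofs are identical, so we give the first.

We begin by showing that $\tl_{\Lambda_a}\subset\tl_{N\cap U_a}$. This is clear if $2a$ is not a root. Otherwise, each of the two copies of $V_a$ is a subgroup of $H_a$. So $\tl_{M_a}$ contains $\tl_{\Lambda_a}\oplus\tl_{\Lambda_a}\oplus0$, and in particular it surjects onto $\tl_{\Lambda_a\times\Lambda_a}=\tl_{\Lambda_a}\oplus\tl_{\Lambda_a}$. Lemma \ref{l:smooth}, applied to the diagonal, gives the inclusion.

Order the positive roots $a_1<a_2<\cdots$ by a generic linear form which is positive on them. Let $U^i$ be the subgroup with Lie algebra $\bigoplus_{j\ge i}V_{a_j}$. By the product decomposition of $N$, the image of $N\cap U^i$ in $U^i/U^{i+1}=V_{a_i}$ is $\Lambda_{a_i}$. Since $U_{a_i}\subset U^i$, the lattice $\tl_{N\cap U^i}$ contains $\tl_{\Lambda_{a_i}}$, and so projects onto it. Lemma \ref{l:smooth}, applied to the zero subspace, gives
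\[
\tl_{N\cap U^i}=\tl_{\Lambda_{a_i}}\oplus\tl_{N\cap U^{i+1}} .
\]
This proves \eqref{e:sum}. The polydiscs $\gamma^{-n}B_a$ eventually contain any bounded subset of $W_{V_a}$. Lemma \ref{l:comm} therefore gives $\tl_{N'}\subset p^{1-\ve}\tl_N$ for large $n$.
\end{proof}

\section{Shimura varieties}\label{s:shim}

\subsection{The congruence tower}\label{s:tower}
Let $G$ be a simply connected semisimple $\Q$-group, with no $\Q$-simple factor compact over $\R$, whose symmetric space $\msf X$ is Hermitian of dimension $d$. Fix a sufficiently small compact open $K^p\subset G(\mathbb A_f^p)$ and put $\Delta=G(\Q)\cap K^p$. For a compact open $K\subset G(\Q_p)$ we have the smooth variety $S_K=(\Delta\cap K)\backslash\msf X$.

By strong approximation $\Delta$ is dense in $G(\Q_p)$. So the $S_{K'}$ with $K'\subset K$ form a $K$-torsor over $S_K$, compatibly with shrinking $K^p$. Moreover, conjugating $K'$ and $K$ by the same element of $G(\Q_p)$ does not change the isomorphism class of $S_{K'}\to S_K$.

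The next lemma reduces general Shimura varieties to this setting. Let $\msf G$ be a reductive $\Q$-group with centre $\msf Z$, such that $G$ is the simply connected cover of its derived group. Let $\msf K^p\subset\msf G(\mathbb A_f^p)$ and $\msf K'\lhd\msf K\subset\msf G(\Q_p)$ be compact open. Put $\Gamma=\msf G(\Q)_+\cap\msf K\msf K^p$ and $\Gamma'=\msf G(\Q)_+\cap\msf K'\msf K^p$. Every component of a congruence cover at $p$ of Shimura varieties has the form $\Gamma'\backslash\msf X\to\Gamma\backslash\msf X$, after conjugating the levels by an element of $\msf G(\mathbb A_f)$.

\begin{lem}\label{l:reduce}
Let $K$ be the preimage of $\msf K$ in $G(\Q_p)$. For small $K^p$ there is a group $K'$, lying between the preimages of $\msf K'$ and of $\msf K\cap\msf K'\msf Z(\Q_p)$, such that $\Gamma'\backslash\msf X\to\Gamma\backslash\msf X$ has essential dimension at $p$ at least $\ed(S_{K'}/S_K;p)$.
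\end{lem}

\begin{proof}
Take $K^p$ mapping into $\msf K^p$. One component of the pullback of the cover to $S_K$ is $H\backslash\msf X$, where $H$ is the preimage of $\Gamma'\msf Z(\Q)$ in $\Delta\cap K$. This component is $S_{K'}$, where $K'$ is generated by $H$ and the preimage of $\msf K'$.
\end{proof}

We use a field isomorphism $\iota:\mathbb C\cong C$ to view the $S_K$ as varieties over $C$; this does not affect essential dimension. A point $h\in\msf X$ gives compatible points $s\in S_K$. The rigid analytic germs $(S_K,s)$ are all identified, for varying $K$ and $K^p$. The tower defines a germ of $G(\Q_p)$-torsor $\rho$ at $s$.

Let $\mg L\subset\Lie G(\Q_p)$ be a lattice with $[\mg L,\mg L]\subset p^2\mg L$, small enough that the exponential identifies it with a subgroup. Put $K_j=\exp(p^j\mg L)$. Let $B$ be a polydisc neighbourhood of $s$ in $S_{K_0}$; it defines a norm on the tangent space at $s$.

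\begin{lem}\label{l:sen}
There is an integer $c$ with the following property. Let $\varphi$ be a map from the closed unit disc to $B$ with $\varphi(0)=s$. If $\rho\circ\varphi_*$ takes values in $K_j$, then $\|\varphi'(0)\|\le|p|^{j-c}$.
\end{lem}

\begin{proof}
A $\Z_p$-local system $\mathbb L$ on a smooth rigid space over $C$ has a geometric Sen operator $\Theta$. This is a linear map from the tangent bundle to $\End(\mathbb L)\otimes\widehat{\mc O}$, compatible with pullback \cite[Theorems 3.3.2 and 3.3.4]{RC1}. On any Shimura variety, the Sen operator of the tower at $p$ is an isomorphism from the tangent bundle onto the nilradical of the Hodge--Tate parabolic. This is the main computation of \cite{RC2} (see \S1.1 there), which extends \cite{Pan} and rests on \cite{DLLZ}. We apply it to the adjoint Shimura datum. If $\mathbb L$ is given by the adjoint action on $\mg L$, it follows that $\Theta_s:T_sS_{K_0}\to\End(\mg L\otimes C)$ is injective.

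Our hypothesis implies that $\varphi^*\mathbb L$ is trivial modulo $p^j$. Translate the origin of the disc to $1$ and restrict to the circle $|z|=1$. It suffices to show that $\Theta(z\,d/dz)$ is divisible by $p^{j-c_0}$ there, for an absolute constant $c_0$ and all large $j$.

Put $R_n=O\langle z^{\pm1/p^n}\rangle$ for $n\le\infty$. Let $\overline R$ be the completed ring of power-bounded functions on the universal profinite \'etale cover of the circle, and let $u_\sigma\equiv1\pmod{p^j}$ be the monodromy matrices. We recall the construction of $\Theta$ by the Tate--Sen method (\cite[Proposition 3.2.6]{BC}, \cite[\S\S2--3]{RC1}). There are absolute constants $n$ and $j_0$ such that for $j\ge j_0$ there is a matrix $M\equiv1\pmod p$ over $\overline R$ for which the cocycle $v_\sigma=M^{-1}u_\sigma\sigma(M)$ factors through $\mathrm{Gal}(R_\infty/R_0)=\Z_p$ and has entries in $R_n$. If $\sigma$ maps to $p^n\in\Z_p$, then $\Theta(z\,d/dz)=p^{-n}M(\log v_\sigma)M^{-1}$, up to sign.

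Modulo $p^j$, the matrix $M$ is invariant under $\mathrm{Gal}(\overline R/R_\infty)$. By almost purity it is congruent modulo $p^{j-1}$ to a matrix $M_1$ over $R_\infty$. Then $\sigma(M_1)\equiv M_1v_\sigma\pmod{p^{j-1}}$. Apply the projection $R_\infty\to R_n$ which discards the monomials not in $R_n$. It is $R_n$-linear and $\sigma$-invariant, and it sends $M_1$ to an invertible matrix. Hence $v_\sigma\equiv1\pmod{p^{j-1}}$, and we can take $c_0=n+1$.
\end{proof}

\subsection{Special points}\label{s:special}
Each $h\in\msf X$ defines a minuscule cocharacter $\mu_h$ of $G^{\mathrm{ad}}_{\mathbb C}$. We normalise it so that its weight one space $\mg g^1$ in $\Lie G_{\mathbb C}$ is the holomorphic tangent space at $h$. Using $\iota$ we get a conjugacy class of cocharacters over $C$. Let $x,A,P,U,T$ be as in \S\ref{s:ex}. Let $\mu$ be the member of this class which is a cocharacter of the image of $T$ in $G^{\mathrm{ad}}$ and is dominant for a chosen Borel subgroup between $T_C$ and $P_C$. Then $U$ is a $T$-group. Put $W=W_U$, and define
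\[
e_p=\max_\iota\,\dim W .
\]
This number depends only on $G$, $\msf X$ and $p$. Call a simple root \emph{special} if $\mu$ takes the value $1$ on it. Then $\dim W=d$ exactly when every special node is circled in the Tits index of $G_{\Q_p}$. In particular $e_p=d$ if $G$ is quasi-split over $\Q_p$.

The following is the usual construction of generic tori (cf.\ \cite{PR}).

\begin{lem}\label{l:torus}
After conjugating $(x,A,P,T)$ by an element of $G(\Q_p)$, and changing $\iota$ without changing the conjugacy class of $\mu$, we may assume that $T$ is defined over $\Q$, that $T(\R)$ fixes a point $h\in\msf X$, and that $\iota(\mu_h)=\mu$.
\end{lem}

\begin{proof}
For each conjugacy class in the Weyl group, choose a prime $\ell\ne p$ at which $G$ splits, and an unramified maximal torus of $G_{\Q_\ell}$ on which Frobenius acts by that class. We use different primes for different classes. At $p$ choose $T$, and at $\infty$ choose a compact maximal torus. Over a local field, the conjugacy class of the centraliser of a regular semisimple element of $\Lie G$ is locally constant. So weak approximation in $\Lie G$ gives a maximal $\Q$-torus conjugate to the chosen one at each of these places.

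Its real points are compact, so they fix some $h\in\msf X$, and $\mu_h$ is a rational cocharacter of this torus. The image of $\mathrm{Gal}(\overline\Q/\Q)$ in the automorphisms of its character group meets every conjugacy class of the Weyl group. By Jordan's lemma it contains the Weyl group. Composing $\iota$ with an automorphism of $\mathbb C$, we can therefore move $\iota(\mu_h)$ to any of its Weyl conjugates.
\end{proof}

\begin{prop}\label{p:stable}
In the situation of Lemma \ref{l:torus}, there exist a contracting element $\gamma\in T(\Q)$ and an analytic germ $\psi:(W,0)\to(S_K,s)$ such that $\psi^*\rho=\rho_U$.
\end{prop}

\begin{proof}
The torus $T$ is anisotropic over $\Q$ and $T(\R)$ is compact, so $T(\Q)\cap K^p$ is cocompact in $T(\Q_p)$. Its image under the valuation map to $X_*(A)\otimes\R$ is thus a lattice, and meets every open chamber. This gives $\gamma$. The group $U(\Q_p)$ is the set of $g\in G(\Q_p)$ such that $\gamma^ng\gamma^{-n}\to1$.

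The group $T(\Q)$ fixes $h$. So it acts on the germ $(S_K,s)$, through branches of Hecke correspondences, and $\delta^*\rho=\delta\rho\delta^{-1}$ for $\delta\in T(\Q)$. The formal completion of $S_K$ at $s$ is that of the compact dual of $\msf X$ at $h$. The exponential map identifies it $T(\Q)$-equivariantly with the completion of $\mg g^1$. Restricting to $W\subset\mg g^1$, we get an equivariant formal immersion $\psi_0:(W,0)\to(S_K,s)$.

We show that $\psi_0$ converges. Choose analytic coordinates $y_j$ at $s$ in which $\gamma$ is given by $y_j\mapsto\alpha_jy_j+g_j(y)$, with $g_j$ of order at least two. Choose coordinates $z_i$ on $W$ in which $\gamma$ is diagonal, with eigenvalues $\beta_i$, and in which the linear part of $\psi_0$ is integral. We have $|\beta_i|<1$. Let $\psi_{j,m}$ be the coefficient of $z^m$ in $y_j\circ\psi_0$. By equivariance, $(\beta^m-\alpha_j)\psi_{j,m}$ is the coefficient of $z^m$ in $g_j\circ\psi_0$, which involves only coefficients of $\psi_0$ of lower degree. There is an $m_0$ such that $|\beta^m-\alpha_j|=|\alpha_j|$ whenever $|m|\ge m_0$. Rescale $y$ and $z$ by a common factor, so that the coefficients of $g_j$ are bounded by $|\alpha_j|$ and the $\psi_{j,m}$ with $|m|<m_0$ are integral. By induction all the $\psi_{j,m}$ are then integral, so $\psi_0$ converges near $0$.

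Put $\rho'=\psi_0^*\rho$. If $B\subset W$ is a small polydisc with $\gamma B\subset B$, then
\[
\gamma^n\rho'(\pi_1(B))\gamma^{-n}=\rho'(\pi_1(\gamma^nB)).
\]
The right hand side tends to $\{1\}$, so $\rho'$ takes values in $U(\Q_p)$. Since $T(\Q)$ is Zariski dense in $T$, Lemma \ref{l:rigid} gives $\rho'=\vt^*\rho_U$ for a linear map $\vt:W\to W$. If $\vt(v)=0$, the whole tower is trivial along a small disc $z\mapsto\psi_0(zv)$, and Lemma \ref{l:sen} forces $v=0$. So $\vt$ is invertible, and we take $\psi=\psi_0\circ\vt^{-1}$.
\end{proof}

\section{Incompressibility of congruence covers}\label{s:ed}

We keep the notation of \S\ref{s:shim}. Our main theorem is the following.

\begin{thm}\label{t:main}
Let $p$ be any prime, let $x$ and $U$ be as in \S\ref{s:ex}, and let $r\ge0$. Let $K'\subset K$ be compact open subgroups of $G(\Q_p)$ such that
\[
K\cap U(\Q_p)=U_{x,r},\qquad K'\cap U(\Q_p)=U_{x,r+1}.
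\]
Then $\ed(S_{K'}/S_K;p)\ge e_p$. In particular, $S_{K'}\to S_K$ is $p$-incompressible if, for some $\iota$, all the special nodes are circled in the Tits index of $G_{\Q_p}$.
\end{thm}

\begin{proof}
Choose $\iota$ such that $\dim W=e_p$. Conjugating $K$ and $K'$ does not change the cover, so we may assume that we are in the situation of Lemma \ref{l:torus}. Let $\gamma$ and $\psi$ be given by Proposition \ref{p:stable}. Put $N=U_{x,r}$ and $N'=U_{x,r+1}$, and fix $0<\ve<1/[N:N']$.

By Proposition \ref{p:tangent} we can choose a good polydisc $B\subset W$ and an integer $n$ with two properties. First, $\psi:B\to S_K$ is defined and $\rho\circ\psi_*=\rho_U$ on $\pi_1(B)$. Second, the differential of $\mc X_{N'_n}(B)\to\mc X_{N_n}(B)$ is divisible by $p^{1-\ve}$.

Put $J=\gamma^nK\gamma^{-n}$ and $J'=\gamma^nK'\gamma^{-n}$. These groups meet $U(\Q_p)$ in $N_n$ and $N_n'$ respectively. On the fundamental group of $X_{N_n}(B)$, the monodromy of the tower takes values in $K\cap N_n$. So $\psi$ lifts to a pointed map $X_{N_n}(B)\to S_{K\cap J}$, which we compose with the projection to $S_J$. The pointed component of the pullback of $S_{J'}\to S_J$ corresponds to $\rho_U^{-1}(J')=\rho_U^{-1}(N'_n)$. It is therefore $X_{N'_n}(B)$, and its degree is at most $[N:N']$.

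Proposition \ref{p:crit} now gives $\ed(S_{J'}/S_J;p)\ge e_p$. This cover is isomorphic to $S_{K'}\to S_K$.
\end{proof}

\begin{cor}\label{c:main}
For any Shimura datum with group $\msf G$, any $p$, $x$ and $r\geq 0$, and any level away from $p$, the cover of the Shimura variety of level $\msf G_{x,r}$ by the one of level $\msf G_{x,r+1}$ has essential dimension at $p$ at least $e_p$. In particular Theorem \ref{t:qs} holds.
\end{cor}

\begin{proof}
Let $K'\subset K$ be given by Lemma \ref{l:reduce}. The group $U$ and its filtration are the same for $G$ and for $\msf G$. The Iwahori factorisation of $\msf G_{x,r+1}$ shows that $\msf G_{x,r+1}\msf Z(\Q_p)\cap U(\Q_p)=U_{x,r+1}$. So Theorem \ref{t:main} applies.
\end{proof}

\begin{ex}\label{e:all}
In the following cases $e_p=d$ for every prime $p$.
\begin{enumerate}
\item The group comes from a Hermitian form of rank $n$ over a CM field, and no signature is $(n/2,n/2)$. At a split place the group is split. At any other finite place the Witt index is at least $n/2-1$, so every node other than the middle one is circled. For odd $n$ there is no condition at all.
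\item The group comes from a quadratic form of rank $n\ge5$ over a totally real field, which is definite or of signature $(n-2,2)$ at each real place. Such a form is isotropic at every finite place, so the first node is circled.
\item The group is the restriction of scalars of $\mathrm{Sp}_{2g}$ from a totally real field.
\end{enumerate}
\end{ex}

At deep level the tower is close to being commutative, and we can do without the Hecke correspondence.

\begin{thm}\label{t:deep}
Let $p$ be any prime, $\mg L\subset\Lie G(\Q_p)$ any lattice, and $K_n=\exp(p^n\mg L)$. Then $S_{K_{n+1}}\to S_{K_n}$ is $p$-incompressible for all sufficiently large $n$.
\end{thm}

\begin{proof}
After scaling $\mg L$ we are in the setting of Lemma \ref{l:sen}, and we take $B$ and $c$ from there. Let $v_i$ be a basis of $\mg L$. For $m\le m'\le2m$, the logarithm identifies $K_m/K_{m'}$ with $p^m\mg L/p^{m'}\mg L$.

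Suppose that $\rho(\pi_1(p^aB))\subset K_m$. With respect to the basis $p^mv_i$, the reduction of $\rho$ modulo $K_{m'}$ is then given by the $p^{m'-m}$-th roots of units $u_i$ on $p^aB$ with $u_i(0)=1$. Let $\ell_i$ be the linear part of $u_i$. On $p^{a+k}B$, for $k\ge2$, we have
\begin{equation}\label{e:lin}
|\ell_i|\le|p|^k,\qquad|\log u_i-\ell_i|\le|p|^{2k-1}.
\end{equation}
Also $\exp\phi$ is a $p^j$-th power whenever $|\phi|\le|p|^{j+2}$. It follows that $\rho(\pi_1(p^{a+j+2}B))\subset K_{m+j}$ for $0\le j\le m$. Doubling $m$ repeatedly, we find that $\rho(\pi_1(p^aB))\subset K_{m}$ for some $m\ge a-O(\log a)$.

For large $n$ we may therefore take
\[
m=\lfloor3n/5\rfloor,\quad a=\lfloor2n/3\rfloor,\quad m'=\lfloor11n/10\rfloor .
\]
Put $b=\lfloor19n/20\rfloor$, so that $2(b-a)-1\ge m'-m+2$. By \eqref{e:lin}, on $p^bB$ the reduction of $\rho$ modulo $K_{m'}$ equals that of $\kappa(\vt)$, where $\vt=p^m\sum\ell_iv_i$ is a linear map to $\mg L\otimes C$. After a small perturbation we may assume that the image $W$ of $\vt$ is defined over $\overline\Q_p$.

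Suppose that $\|v\|=1$ and $\vt(v)\in p^{c+3}\mg L\otimes O$. Then the monodromy along the disc $z\mapsto p^bzv$ lies in $K_{b+c+1}$, which contradicts Lemma \ref{l:sen}. Hence $\vt$ is injective, and
\[
\vt(p^bB)\supset p^{b+c+3}\bigl(W\cap(\mg L\otimes O)\bigr).
\]

Fix $0<\ve<p^{-\dim G}$. Apply Lemma \ref{l:comm} to the commutative pair $(\mg L\otimes\Q_p,W)$ and the lattice $\Lambda=p^n\mg L$. It gives a polydisc $B'=p^{-k}\Lambda_W$, with $k\le2d/\ve$, such that the differential of $\mc X_{p\Lambda}(B')\to\mc X_\Lambda(B')$ is divisible by $p^{1-\ve}$. For large $n$ we have $n-k\ge b+c+3$, so $\vt^{-1}$ maps $B'$ into $p^bB$. Since $m\le n<m'$, this map lifts to $X_\Lambda(B')\to S_{K_n}$, and $X_{p\Lambda}(B')$ is a component of the pullback of $S_{K_{n+1}}$. Its degree is at most $p^{\dim G}$, and we conclude by Proposition \ref{p:crit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:almost}]
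We use Lemma \ref{l:reduce} with $\msf G=G$. For almost all $p$, the closure of $G$ in $\GL_{m,\Z_p}$ is reductive. Then $G$ is quasi-split at $p$, and its principal congruence subgroups are the $G_{x,n}$ for a hyperspecial point $x$. The proof of Corollary \ref{c:main} then applies for all $n\ge1$.

For each remaining $p$ and all large $n$, the subgroup of level $p^n$ is $K_n=\exp(p^n\mg L)$, where $\mg L=\Lie G(\Q_p)\cap M_m(\Z_p)$. These groups are torsion free, so $K_n\cap K_{n+1}\msf Z(\Q_p)=K_{n+1}$. Hence Theorem \ref{t:deep} applies.
\end{proof}

\begin{rem}\label{r:left}
The cases which remain open are those in which, for every $\iota$, a special node lies in the anisotropic kernel of $G_{\Q_p}$, and the level is too small for Theorem \ref{t:deep}. For a given $G$ this concerns finitely many primes, and there we obtain only the lower bound $e_p$. For example, if $G$ is absolutely simple of type $E_7$ and not split at $p$, then $e_p=26$ while $d=27$. If $G$ is anisotropic at $p$, then $e_p=0$.
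\end{rem}

\section{Abelian varieties}\label{s:ab}

In this section $p$ is odd and $k$ is an algebraically closed field of characteristic different from $p$. Cohomology is \'etale cohomology with coefficients in $\F_p$, and we ignore Tate twists.

Let $G=(\Z/p\Z)^m$. The ring $H^*(BG)$ is the tensor product of the exterior algebra on $H^1(BG)$ with the polynomial algebra on the first Chern classes of a basis of characters. Let $\xi\in H^m(BG)$ be the product of a basis of $H^1(BG)$. Up to a nonzero scalar, it does not depend on the basis. The proof of the next lemma uses the stratification argument of Duflot \cite{Duf} and Atiyah--Bott \cite{AB}.

\begin{lem}\label{l:vanish}
Suppose that $G$ acts faithfully on a smooth connected quasiprojective variety $Y$ of dimension $e$ over $k$. If $m>2e$, then $\xi$ maps to zero in $H_G^m(Y)$.
\end{lem}

\begin{proof}
For a subgroup $H\subset G$ of rank $r$, let $Y_H$ be the smooth locally closed subvariety of points with stabiliser $H$. The group $H$ acts faithfully on the normal spaces of $Y_H$, so $\dim Y_H\le e-r$. A choice of complement to $H$ in $G$ gives
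\[
H_G^*(Y_H)=H^*(Y_H/G)\otimes H^*(BH).
\]
Choose a basis of $H^1(BG)$ of which $m-r$ elements vanish on $H$. The product of these elements comes from $H^{m-r}(Y_H/G)$. This group is zero, because $m-r>2(e-r)$. So $\xi$ vanishes on every $Y_H$.

Over a connected component of $Y_H/G$, the normal bundle is a sum of bundles $N_\chi\otimes\chi$, where $\chi$ runs over the nontrivial characters of $H$. Its top Chern class equals $1\otimes\prod_\chi c_1(\chi)^{\mathrm{rk}N_\chi}$ modulo terms of positive degree on $Y_H/G$. Hence it is not a zero divisor in $H_G^*(Y_H)$.

Let $Y_r$ be the open set where the stabiliser has rank at most $r$. We show by induction that $\xi$ vanishes on $Y_r$. If it vanishes on $Y_{r-1}$, the Gysin sequence gives $\xi|_{Y_r}=i_*\eta$, where $i$ is the inclusion of the union of the $Y_H$ with $H$ of rank $r$. Then $0=i^*\xi=i^*i_*\eta$ is the product of $\eta$ with the top Chern class of the normal bundle. So $\eta=0$.
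\end{proof}

\begin{thm}\label{t:ab}
Let $X$ be a smooth connected projective variety over $k$. Suppose that $x_1,\dots,x_m\in H^1(X)$ have nonzero product, and let $X'\to X$ be the $G$-torsor which they define. Then $\ed(X'/X;p)\ge m/2$.
\end{thm}

\begin{proof}
The $x_i$ are linearly independent, so $X'$ is connected. Let $F_1/k(X)$ be an extension of degree prime to $p$ over which the cover descends to a subfield $F_0$ of transcendence degree $e=\ed(X'/X;p)$. The torsor remains connected over $F_1$. Taking $F_0$ algebraically closed in $F_1$, we may assume that the $G$-action descends too. This gives a Galois extension $E_0/F_0$ with group $G$.

We apply Gabber's theorem on alterations of degree prime to $p$ \cite[Expos\'e X, Theorem 2.1]{IT}. After an extension of degree prime to $p$, the field $F_0$ has a smooth projective model over which $E_0$ is unramified outside a strict normal crossings divisor. We replace $F_1$ by a compositum, which can again be chosen of degree prime to $p$. The normalisation of this model in $E_0$ is a tame cover, so it is log regular by Abhyankar's lemma. Functorial resolution of log regular schemes \cite[Expos\'e VIII, \S3.4]{IT} then gives a smooth projective $G$-variety $Y$ with function field $E_0$.

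Let $Z$ be a normal projective model of $F_1$ which maps to both $X$ and $Y/G$. The variety $Z'=Z\times_XX'$ is normal and $Y\to Y/G$ is finite. So the equivariant rational map $Z'\dashrightarrow Y$ is a morphism. The composite
\[
H^m(BG)\to H_G^m(Y)\to H^m_G(Z')=H^m(Z)
\]
sends $\xi$ to a nonzero multiple of the pullback of $x_1\cdots x_m$. The map $Z\to X$ has degree prime to $p$, so it is injective on top degree cohomology. By Poincar\'e duality on $X$, it is injective on all of $H^*(X)$. Thus $\xi$ is nonzero in $H^m_G(Y)$, and Lemma \ref{l:vanish} gives $m\le2e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:abintro}]
The ring $H^*(A)$ is the exterior algebra on $H^1(A)$, which has dimension $2\dim A$. The map $[p]$ is the torsor defined by a basis of $H^1(A)$, so Theorem \ref{t:ab} applies with $m=2\dim A$.
\end{proof}

\begin{rem}
\begin{enumerate}
\item The bound in Theorem \ref{t:ab} is attained on products of curves.
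\item For $p=2$ the class $\xi$ depends on the basis, and Lemma \ref{l:vanish} fails. We do not know whether $[2]$ is always $2$-incompressible in odd characteristic.
\end{enumerate}
\end{rem}

\end{document}
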